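\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The modular double and the KZ equations for $SL(2,\C)$]
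{$6j$-symbols for the modular double and the Knizhnik--Zamolodchikov equations for the $SL(2,\C)$ group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $6j$-symbols for the Faddeev modular double with $|b|=1$, $b^2\notin\R$, are the connection coefficients of the Knizhnik--Zamolodchikov equations for four unitary principal series representations of $SL(2,\C)$, with $\ka=(1+b^2)^{-1}$. Thus, on the four-punctured sphere, $SL(2,\C)$ Chern--Simons theory at level one is unitarily equivalent to quantum Teichm\"uller theory. Along the way we construct the unitary parallel transport for these equations and prove its asymptotic completeness.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $6j$-symbols compare two ways of decomposing a triple tensor product of representations. For $SU(2)$ they are the Racah polynomials. For the unitary principal series of $SL(2,\C)$ they are hypergeometric functions of the complex field \cite{Ism,DS}. For Faddeev's modular double \cite{Fad} they were found by Ponsot and Teschner \cite{PT}, and up to normalization they coincide with the hyperbolic hypergeometric function of Ruijsenaars \cite{Ruij}.

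The last two objects look unrelated. Representations of $SL(2,\C)$ carry an integer and a real label, whereas the modular double deforms a real algebra and its representations carry one real label. Nevertheless, Derkachov, Sarkissian and Spiridonov \cite{DSS} showed that the complex $6j$-symbols are the $b\to i$ limit of the Ponsot--Teschner symbols. One may ask whether the symbols of the modular double can be found in the representation theory of $SL(2,\C)$ before any limit is taken.

For finite-dimensional representations, quantum $6j$-symbols are recovered from the undeformed group as connection coefficients of the Knizhnik--Zamolodchikov (KZ) equations \cite{Koh,Dri}. For the principal series, a statement of this kind is predicted by complex Chern--Simons theory. Witten's quantization \cite{Wit} (see also \cite{AG}) gives a formally unitary connection which depends on an integer level and a real parameter. Its genus zero version is a pair of KZ equations, one holomorphic and one antiholomorphic. Physical arguments \cite{CJ,Dim,Mik} predict that at level one this theory is equivalent to quantum Teichm\"uller theory, whose fusion kernel is the Ponsot--Teschner symbol \cite{TV}. The prediction is supported by quantization in a different polarization, attached to a triangulation \cite{AK,Dim}. To our knowledge, the monodromy of Witten's connection itself has been determined rigorously only for the torus without punctures \cite{AM,AMR}, where the equations have constant coefficients. For level zero there are conjectures of Gaiotto and Teschner \cite{GT}.

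In this paper we prove the level one prediction for the sphere with four punctures and arbitrary unitary principal series representations. Theorem \ref{th1} says that the KZ equations define a flat unitary parallel transport, and describes the behaviour of all solutions when two points collide. Only the intermediate representations in an affine Weyl alcove survive in this limit, which is how two labels turn into one. Theorem \ref{th2} says that the operator relating two such collisions is the Ponsot--Teschner $6j$-symbol. We do not treat other surfaces or other levels.

The proof borrows several ideas. The elliptic form of the KZ equation is known, see \cite{FLNO}, and its series solutions are affine Harish-Chandra series as in \cite{EK}. The scattering argument adapts methods of Graf \cite{Graf} and of Deift and Simon \cite{DeS}. Difference equations are obtained by moving an auxiliary point, as for the Verlinde loop operators of \cite{AGGTV,DGOT,GT}. We realize this by the elliptic Dunkl operator of type $BC_1$ \cite{Cha} and a connection of the kind studied in \cite{CEE}.

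\section{KZ equations for the principal series}

A \emph{pair} is $x=(x,x')\in\C^2$ with $x-x'\in\Z$. Numerical constants are the same in both components, so that $(1+x)'=1+x'$. The complex gamma function is ${\bf\Gamma}(x)=\Gamma(x)/\Gamma(1-x')$. A parameter $x\in\LL:=\frac12\Z+i\R$ is regarded as a pair with $x'=-\bar x$. We put $\N=\{0,1,\dots\}$ and fix
\[
\ka\in\tfrac12+i\R,\qquad \ka\ne\tfrac12,\qquad \ka'=-\bar\ka=\ka-1 .
\]
The integer $\ka-\ka'=1$ is the level.

Let $a_1,\dots,a_4\in\LL$, with $\sum(a_k-a_k')$ even, label four unitary principal series representations. The multiplicity space of the fourth in the product of the first three is realized as $L^2(\C,d^2x)$, cf.\ \cite{DS}. Put $j_k=(a_k-1)/2$ and $j=j_1+j_2+j_3-j_4$. The holomorphic Casimir operator of the first two factors acts by
\[
\Omega_{12}=x^2(1-x)\pa_x^2+\big[(j-1)x^2+2j_2x(x-1)-2j_1x\big]\pa_x+2j_2(j_1-jx),
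\]
and $\Omega_{23}$ is obtained by $x\to1-x$, $a_1\leftrightarrow a_3$. The replacement $x\to\bar x$, $a_k\to a_k'$ gives the formal adjoints $\Omega^\dagger$. The complex $6j$-symbols are the overlaps between the eigenfunctions of $\Omega_{12}$ and $\Omega_{23}$. The KZ equations are
\begin{equation}\label{KZ}
\ka\,\pa_z\phi=\Big(\frac{\Omega_{12}}z+\frac{\Omega_{23}}{z-1}\Big)\phi,\qquad
\ka'\pa_{\bar z}\phi=\Big(\frac{\Omega_{12}^\dagger}{\bar z}+\frac{\Omega_{23}^\dagger}{\bar z-1}\Big)\phi .
\end{equation}

We pass to elliptic coordinates. Let $(\omega_0,\dots,\omega_3)=(0,\frac12,\frac\tau2,\frac{1+\tau}2)$, let $\vartheta_r(u)$ be the Jacobi theta function vanishing at $\omega_r$, and let $\wp_r=-(\log\vartheta_r)''$. Put
\[
x=\frac{\wp_0(u)-\wp_0(\omega_2)}{\wp_0(\omega_1)-\wp_0(\omega_2)},\qquad z=x(\omega_3),\qquad q=e^{\pi i\tau},\qquad t=\im\tau,\qquad y=\im u .
\]
The upper half-plane of $\tau$ is the universal cover of $\C\setminus\{0,1\}$, and $z\to0$ as $\tau\to i\infty$. Define $\theta_r\in\LL$ by
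\[
\theta_0+\theta_1=a_3-a_4,\quad \theta_0-\theta_1=a_1-a_2,\quad
\theta_3+\theta_2=a_1+a_2-\ka,\quad \theta_3-\theta_2=a_3+a_4-\ka .
\]
The integers $n_r=\theta_r-\theta_r'$ have an odd sum. Set
\[
\Psi=c(\tau)\,\phi\prod_{r=0}^3\vartheta_r^{\,k_r}\,\bar\vartheta_r^{\,k_r'},\qquad k_r=\tfrac12-\theta_r\ \ (r=1,2,3),\qquad \sum_{r=0}^3k_r=\ka .
\]
For a suitable scalar function $c(\tau)$, equations \eqref{KZ} become
\begin{equation}\label{heat}
4\pi i\ka\,\pa_\tau\Psi=H\Psi,\qquad -4\pi i\ka'\pa_{\bar\tau}\Psi=H^\dagger\Psi,
\end{equation}
\[
H=\pa_u^2-V,\qquad V=\sum_{r=0}^3\big(\theta_r^2-\tfrac14\big)\wp_r(u).
\]
Indeed, the identity $2\pi i\,\pa_\tau x=(\log\vartheta_3)'\,\pa_ux$ shows that the first order terms cancel. What remains is an even elliptic potential, which is determined up to a constant by the local exponents.

Up to a constant factor, $\phi\mapsto\Psi$ is a unitary map onto the space $\cH_\tau$ of functions which satisfy
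\begin{equation}\label{refl}
\begin{gathered}
\Psi(-u)=(-1)^{n_0}\Psi(u),\qquad \Psi(1-u)=(-1)^{n_1}\Psi(u),\\
\Psi(\tau-u)=(-1)^{n_2}e^{4\pi i\re\ka(u-\tau/2)}\Psi(u)
\end{gathered}
\end{equation}
and are square integrable on the cylinder $0<y<t/2$, $\re u\in\R/\Z$. By a \emph{solution} we mean a weakly continuous family $\Psi(\tau)\in\cH_\tau$ satisfying \eqref{heat} in the sense of distributions away from the half-periods. No boundary conditions are imposed at the half-periods.

For $V=0$ the equations have the plane wave solutions
\[
e_a(u)=e^{\pi iau}q^{a^2/4\ka}\quad(\text{first equation}),\qquad E_a=e^{2\pi i\re(au+\tau a^2/4\ka)}\quad(\text{both equations}).
\]
The wave $E_a$ has the periodicity required by \eqref{refl} if $a$ belongs to
\[
\LL_0=\{a\in\LL:\ a-a'\equiv n_0+n_1\bmod2\}.
\]
We denote by $da$ the length measure on this union of lines. The substitution
\begin{equation}\label{flip}
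\check\Psi(u)=e^{-2\pi i\re\ka(u-\tau/4)}\,\Psi(\tau/2-u)
\end{equation}
exchanges the two ends of the cylinder. It preserves \eqref{heat} and \eqref{refl} with $(\theta_0,\theta_1)\leftrightarrow(\theta_2,\theta_3)$, and it sends $E_a$ to $E_{\check a}$, where $\check a=-a-\ka$. We use it throughout to transfer statements from the lower end to the upper one.

\section{Relation to $6j$-symbols for the modular double}

Put
\[
b=\bar\ka/|\ka|,\qquad Q=b+b^{-1}=1/|\ka|,\qquad \langle x\rangle=bx+b^{-1}x'.
\]
Then $1+b^2=1/\ka$, $\langle\ka\rangle=0$, and for every pair
\begin{equation}\label{key}
x/\ka=(x-x')+b\langle x\rangle .
\end{equation}
We describe a pair $a$ by $n=a-a'$ and $p=\langle a\rangle/2$, so that $a=\ka n+2|\ka|p$. It belongs to $\LL$ exactly when $p\in i\R$. The reflections $a\to-a$ and $a\to-a-2\ka$ send $(n,p)$ to $(-n,-p)$ and $(-n-2,-p)$. A fundamental domain for them is the alcove
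\[
\mathbb A=\{a\in\LL_0:\ -1<\re(a/\ka)<0\}.
\]
Hence functions on $\mathbb A$ are the same as even functions of $p\in i\R$.

Let $G_\ka(x)=(2\pi)^{x/2\ka}/\Gamma_2(x|1,\ka)$, where $\Gamma_2$ is the double gamma function \cite{Bar}. It is entire, has simple zeros at $-\N-\ka\N$, and satisfies
\begin{equation}\label{G}
G_\ka(x+\ka)=\Gamma(x)G_\ka(x),\qquad G_\ka(x+1)=\mathrm{const}\cdot\ka^{x/\ka}\,\Gamma(x/\ka)\,G_\ka(x).
\end{equation}
For a pair $x$ put ${\bf G}(x)=G_\ka(x)/G_{\bar\ka}(1-x')$, so that ${\bf G}(x+\ka)={\bf\Gamma}(x){\bf G}(x)$. With $\nu_\pm=(1+\theta_0\pm\theta_1)/2$ and $\check\nu_\pm=(1+\theta_2\pm\theta_3)/2$, define
\[
\cN(a)=\frac{2^{-a\check a/\ka-a'\check a'/\ka'}}{{\bf G}(-a)\,{\bf G}(-\check a)}
\prod_\pm{\bf G}\big(\nu_\pm-\tfrac a2\big){\bf G}\big(\nu_\pm+\ka+\tfrac a2\big)
{\bf G}\big(\check\nu_\pm-\tfrac{\check a}2\big){\bf G}\big(\check\nu_\pm+\ka+\tfrac{\check a}2\big).
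\]
On $\LL_0$ all factors in the numerator have modulus one. By \eqref{G} and \eqref{key},
\begin{equation}\label{mu}
|\cN(a)|^{-2}=c_\ka\,\mu(p),\qquad \mu(p)=-4\sin(2\pi bp)\sin(2\pi p/b),
\end{equation}
where $c_\ka>0$ depends only on $\ka$. This is the Plancherel density of the modular double. Let $L^2(\mu)$ be the corresponding space of even functions on $i\R$.

\begin{theorem}\label{th1}
Every element of $\cH_{\tau_0}$ is the value of exactly one solution of \eqref{heat} on the upper half-plane, and the norm of this solution is constant. For every solution there is a unique $f\in L^2(\mu)$ such that, along every vertical line,
\[
\lim_{\tau\to i\infty}\Big\|\Psi(\tau)-\int_{\mathbb A}\cN(a)\,\mu(p)f(p)\,E_a\,da\Big\|_{\cH_\tau}=0 .
\]
The map $\Psi\mapsto f$ is unitary up to a factor depending only on $\ka$.
\end{theorem}

The substitution $z\to1-z$, $x\to1-x$, $a_1\leftrightarrow a_3$ preserves \eqref{KZ}. In elliptic coordinates it is $(u,\tau)\to(u/\tau,-1/\tau)$, $\theta_1\leftrightarrow\theta_2$, and it multiplies $\Psi$ by $e^{2\pi i\re(\ka u^2/\tau)}$ and a function of $\tau$. We mark the objects of this second channel by a tilde. Theorem \ref{th1} assigns to a solution a second function $\tilde f$, which describes its behaviour as $z\to1$. So we have a unitary operator
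\[
K:\ f\mapsto\tilde f .
\]

Let $S_b$ be the hyperbolic gamma function, $S_b(x+b^{\pm1})=2\sin(\pi b^{\pm1}x)S_b(x)$, normalized as in \cite{DSS}. We write $S_b(x\pm p)=S_b(x+p)S_b(x-p)$. Put $p_k=\langle a_k\rangle/2\in i\R$ and
\[
(\alpha_1,\dots,\alpha_4)=\tfrac Q2+(p_3-p_4,\ p_1-p_2,\ p_1+p_2,\ -p_3-p_4),\qquad \beta_k=Q-\alpha_k=\bar\alpha_k .
\]
The parameters $\tilde\alpha_k,\tilde\beta_k$ are obtained by $p_1\leftrightarrow p_3$. Define
\begin{equation}\label{J}
J(p,\tilde p)=\int_{i\R+0}S_b(v\pm p)\,S_b(v+p_1-p_3\pm\tilde p)\,S_b\big(\tfrac Q2+p_3\pm p_4-v\big)S_b\big(\tfrac Q2-p_1\pm p_2-v\big)\,dv .
\end{equation}

\begin{theorem}\label{th2}
There is a constant $\zeta\neq0$ such that, for compactly supported $f$,
\begin{equation}\label{main}
(Kf)(\tilde p)=\zeta\int_{i\R_+}\frac{\prod_{k=2}^4S_b(\tilde\alpha_k\pm\tilde p)}{S_b(\alpha_1\pm p)}\,J(p,\tilde p)\,f(p)\,\mu(p)\,|dp| .
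\end{equation}
\end{theorem}

The function \eqref{J} is the Ponsot--Teschner integral $J_b$ of \cite[Section 3]{DSS}, with $(\alpha_1',\dots,\alpha_4',\alpha_s',\alpha_t')$ there equal to $(p_4,p_3,p_2,p_1,p,\tilde p)$. The other $S_b$-factors in \eqref{main} are phases, each depending on one of the two variables. So $K$ is the $6j$-symbol of the modular double.

The loop around $z=0$ acts by $\tau\to\tau+2$. It multiplies $E_a$ by $e^{\pi i\re(a^2/\ka)}=e^{2\pi ip^2}e^{\pi in^2/2}$, and the last factor is constant on $\LL_0$. Consequently the monodromy of \eqref{KZ} is generated, up to scalars, by
\[
e^{2\pi ip^2}\qquad\text{and}\qquad K^{-1}e^{2\pi i\tilde p^2}K .
\]
Up to the choice of orientation, these are the two Dehn twists of quantum Teichm\"uller theory on the four-holed sphere \cite{TV}, with central charge $1+6Q^2\in(1,25)$.

For $\im\ka\to-\infty$, $\delta=1/(2|\ka|)$ and $a_k=N_k/2+i\sigma_k$, we have $b=i+\delta$ and $p_k=i(N_k/2+\sigma_k\delta)$ up to $O(\delta^2)$. This is the scaling of \cite{DSS}. The degeneration found there therefore corresponds to the classical limit $\ka\to\infty$ of \eqref{KZ}.

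The rest of the paper contains the proofs. The letter $C$ denotes positive constants.

\section{The $\tau\to i\infty$ limit}

\subsection{Parallel transport}
A \emph{test section} is a smooth element of $\cH_\tau$ vanishing near the half-periods. The following fact is standard for cone operators \cite{GM}.

\begin{lemma}\label{core}
Let $r=0$ or $1$, let $\psi\in\cH_\tau$ be supported near $\omega_r$, and let $H\psi\in L^2$. Then $|u-\omega_r|^{-1}\psi\in L^2$, and $\psi$ is a limit of test sections in the graph norm of $H$. The same holds for $H^\dagger$.
\end{lemma}

\begin{proof}
Take $r=0$ and drop the bounded part of $V$. Expand $\psi$ in the functions $|u|^se^{im\arg u}$ with $\re s=-1$. By \eqref{refl}, $m\equiv n_0\bmod2$. The operator $u^2H$ multiplies the Mellin transform by $\frac14(s+m-1)^2-\theta_0^2$. The zeros $s=1-m\pm2\theta_0$ of this polynomial have odd real part. Hence the Mellin transform of $\psi$ is holomorphic for $\re s<1$, which gives the first claim.

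Multiply the transform by $\prod(s-s_k)/(s-s_k-\ve)$, where $s_k$ are the finitely many zeros on $\re s=1$. The resulting $\psi_\ve$ tends to $\psi$ in the graph norm. Both $|u|^{-2}\psi_\ve$ and $|u|^{-1}\nabla\psi_\ve$ are in $L^2$, so $\psi_\ve$ can be cut off near $0$.
\end{proof}

Since $H$ and $H^\dagger$ commute, it follows that their maximal domains agree near the lower end, and that $\|H\psi\|=\|H^\dagger\psi\|$ for $\psi$ supported there.

Put $c=1/(4\pi\ka)$. Let $h(y,t)$ be a smooth real function equal to $0$ near $y=0$ and to $\frac12$ near $y=t/2$. Set
\[
P=2c\,\pa_u+ih,\qquad T=P^2-4c^2V .
\]
The operator $T$ respects \eqref{refl}. It equals $4c^2H$ near the lower end, and also near the upper end after \eqref{flip}. Let $\cD$ be its maximal domain with the graph norm. Test sections are dense in $\cD$, and by ellipticity this norm controls two derivatives away from the half-periods.

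\begin{lemma}\label{prop}
Along a segment in the $\tau$-plane, every initial value in $\cH_\tau$ has exactly one solution, and its norm is constant. Solutions starting in $\cD$ are bounded in $\cD$ on the segment. Duhamel's formula holds for solutions of the inhomogeneous equation with a bounded right-hand side.
\end{lemma}

\begin{proof}
Identify the spaces $\cH_\tau$ unitarily by stretching the middle of the cylinder and adjusting phases, keeping $\Psi$ fixed near the lower end and $\check\Psi$ near the upper end. The domain $\cD$ is then constant, and the equation reads $\dot\psi=\cA\psi$ with $\cA:\cD\to\cH$ skew-symmetric. Near the ends $\cA=c_1H-\bar c_1H^\dagger$ with a constant $c_1$. In the middle, first order terms are added.

Let $N=1+T^*T$. We claim that $|\re(\cA\chi,N\chi)|\le C\|\chi\|_\cD^2$ on the domain of $N$. Use a partition of unity. The terms supported in the middle are bounded by integration by parts, because $[\cA,N]$ has order at most four. For $\chi$ supported near an end, both $\chi$ and $H\chi$ lie in $\cD$, and
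\[
(H^\dagger\chi,H^\dagger H\chi)=(H\chi,H^2\chi)=\overline{(H\chi,H^\dagger H\chi)} .
\]
So $\re(\cA\chi,N\chi)=0$ in this case, and the claim follows.

Replace $\cA$ by the bounded skew-adjoint operator $(1+\ve N)^{-1}\cA(1+\ve N)^{-1}$. By the claim and Gronwall's inequality, the solutions with initial value in $\cD$ are bounded in $\cD$ uniformly in $\ve$. A weak limit is a $\cD$-valued solution, and its norm is constant. This works in both directions of time. Since test sections are dense in $\cD$, an arbitrary solution can be paired with the $\cD$-valued ones. This gives uniqueness and Duhamel's formula.
\end{proof}

\subsection{Propagation estimates}
On a vertical line the equation is $\pa_t\psi=\cA\psi$ with $\cA=cH-\bar cH^\dagger$. Write $\dot B=[\pa_t-\cA,B]$. The operators
\[
\mathsf v=i(c\,\pa_u+\bar c\,\pa_{\bar u}),\qquad \varpi=c\,\pa_u-\bar c\,\pa_{\bar u},\qquad \xi=\mathsf v-h
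\]
are symmetric, $\dot y=\mathsf v$, and $P=\varpi-i\xi$. The wave $E_a$ has velocity $\mathsf v=-\re(a/2\ka)$. Thus $\mathbb A$ is the set of waves with $0<\mathsf v<\frac12$, which stay inside the growing cylinder.

For large $t$ and $y\le t/4$ choose $h=t^{-1/2}h_0(y/\sqrt t)$, where $h_0$ is nondecreasing, $h_0(s)=0$ for $s\le1$ and $h_0(s)=s$ for $s\ge2$. Extend it by $h(t/2-y,t)=\frac12-h(y,t)$. Then
\[
0\le h_y\le C/t,\qquad h_{yy}=O(t^{-3/2}),\qquad h_t+hh_y=O(t^{-3/2}).
\]
Within distance $\sqrt t$ of an end, $\dot T=-4c^2\pa_tV$ is exponentially small. In the remaining region $V=O(e^{-2\pi\sqrt t})$. Therefore
\[
\dot T=2i\,h_y\,\xi P+O(t^{-3/2})
\]
as an operator $\cD\to\cH$. Let $\psi$ be a $\cD$-valued solution and apply Duhamel's formula to $T\psi$. Commuting $h_y$, $\xi$ and $\varpi$ in the resulting expressions costs $O(t^{-3/2})$, so
\begin{align*}
\pa_t\|T\psi\|^2&=-4\,(h_y\xi P\psi,\xi P\psi)+O(t^{-3/2})\|\psi\|_\cD^2,\\
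\pa_t\re(T\psi,\psi)&=2\,(h_y\xi\psi,\xi\psi)+O(t^{-3/2})\|\psi\|_\cD^2 .
\end{align*}
The first line bounds $\|\psi\|_\cD$, and the second can then be integrated:
\begin{equation}\label{est}
\sup_{t\ge1}\|\psi(t)\|_\cD<\infty,\qquad \int^\infty\|\xi\psi\|^2_{L^2(I_t)}\frac{dt}t<\infty,\qquad I_t=\{t/8\le y\le3t/8\}.
\end{equation}

\subsection{One end of the cylinder}
Let $H_0=H|_{q=0}$ act on the half-cylinder $y>0$ with the first two conditions \eqref{refl}. By Lemma \ref{core} it is a normal operator. Let $\cD_0$ be its domain and $\cA_0$ the closure of $cH_0-\bar cH_0^*$. Let $f_a(u)=e^{\pi iau}(1+O(e^{-2\pi y}))$ solve the hypergeometric equation $H_0f_a=-\pi^2a^2f_a$. A \emph{free wave} is an integral $\int\varphi(a)E_a\,da$ with $\varphi\in L^2(\LL_0)$, and $\varphi$ is its \emph{amplitude}.

\begin{lemma}\label{model}
For every $\psi$, the vector $e^{t\cA_0}\psi$ is asymptotic in $L^2(y>0)$ to a free wave as $t\to\infty$.
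\end{lemma}

\begin{proof}
We use the expansion in generalized eigenfunctions \cite{Ber}. For spectrally almost every eigenvalue $-\pi^2a^2$, these are smooth joint eigenfunctions $E$ of $H_0$ and $H_0^\dagger$ away from the half-periods, and $y^{-1}E\in L^2(y>1)$.

Real $a$ do not contribute. If $a\in\R_{>0}\setminus\frac12\Z$, periodicity and the growth condition force $E\propto|f_a|^2$. Then $f_a$ is an eigenvector of the whole monodromy group, which happens for countably many $a$ only. So it suffices to exclude square integrable $E$ with $a$ real, and such an $E$ is again a multiple of $|f_a|^2$ with $a>0$. Positivity makes $n_0,n_1$ even. Single-valuedness makes the exponents of $f_a$ at $0$ and $\frac12$ real, so they equal $\frac12+m_0$ and $\frac12+m_1$ with $m_0,m_1\in\Z$. Square integrability gives $m_0,m_1\ge0$. Then $f_a$ is $(\sin\pi u)^{1/2+m_0}(\cos\pi u)^{1/2+m_1}$ times a polynomial in $\sin^2\pi u$, which contradicts its decay.

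For $a\notin\R$, periodicity forces $a\in\LL_0$, and $E$ is a combination of $f_a\overline{f_{-a}}$ and $f_{-a}\overline{f_a}$. Hence the vectors $\psi=\int f_a\overline{f_{-a}}\,dm(a)$, with $m$ a finite measure of compact support in $\LL_0\setminus\R$, are dense. Since $\psi\in L^2$, the Fourier transform of $m$ on each line of $\LL_0$ is square integrable on a half-line. By the theorem of F. and M. Riesz, $m$ is absolutely continuous. After a further spectral cutoff its density is bounded.

For such $\psi$, the Riemann--Lebesgue lemma and dominated convergence give the assertion on $y>1$. On $y<1$ both the free wave and $e^{t\cA_0}\psi$ tend to zero. For the latter, use its weak convergence to zero and the compactness of the restriction map $\cD_0\to L^2(y<1)$, which follows from Lemma \ref{core}.
\end{proof}

\subsection{Asymptotic completeness}

\begin{proposition}\label{compl}
On a vertical line, every solution is asymptotic to a free wave with a unique amplitude $\varphi\in L^2(\mathbb A)$, and the map $\psi\mapsto\varphi$ is unitary.
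\end{proposition}

\begin{proof}
If $\varphi\in C_c^\infty(\mathbb A)$, the free wave decays faster than any power of $t$ outside a region $\ve t<y<(\frac12-\ve)t$, and $V$ is exponentially small in this region. After a cutoff it solves the equation up to an integrable error. So there is a solution with amplitude $\varphi$ and norm $\|\varphi\|$. It remains to show that every $\cD$-valued solution $\psi$ has an amplitude.

In this proof put $\xi=\mathsf v-y/t$, which agrees with the previous definition on $I_t$. For a smooth function $\chi$, constant near $0$ and with $\chi''$ of compact support, let
\[
B=\chi(y/t)+\tfrac12\big(\chi'(y/t)\,\xi+\xi\,\chi'(y/t)\big).
\]
For the evolution $e^{t\cA_0}$ we have $\dot B=t^{-1}\xi\,\chi''(y/t)\,\xi+O(t^{-2})$. Take first a convex $\chi$ with $\chi''>0$ on $[\frac18,\frac38]$. The form $B$ is bounded on $\cD_0$ uniformly in $t$, so
\[
\int^\infty\|\xi e^{t\cA_0}\psi_0\|^2_{L^2(I_t)}\frac{dt}t\le C\|\psi_0\|^2_{\cD_0}.
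\]

Now take $\chi=1$ on $[0,\frac18]$ and $\chi=0$ on $[\frac38,\infty)$. The difference $H-H_0$ is exponentially small for $y\le3t/8$. By the last estimate and \eqref{est}, $(B\psi(t),e^{t\cA_0}\psi_0)$ converges uniformly for $\|\psi_0\|_{\cD_0}\le1$. Choose $t_m\to\infty$ such that $\|\xi\psi(t_m)\|_{L^2(I_{t_m})}\to0$. The sequence $e^{-t_m\cA_0}\chi(y/t_m)\psi(t_m)$ is bounded in $\cD_0$ and Cauchy in the dual of $\cD_0$. It therefore converges in $L^2$.

By Lemma \ref{model}, $\chi\psi(t_m)$ is asymptotic to a free wave. By \eqref{flip}, so is $(1-\chi)\psi(t_m)$. Restricting a free wave to $0<y<t/2$ asymptotically restricts its amplitude to $\mathbb A$. Hence $\psi(t_m)$ approaches one of the solutions constructed above. The distance between two solutions is constant, so $\psi$ equals that solution.
\end{proof}

\section{Series solutions and wave packets}

Until the last paragraph of Section \ref{kernel} we assume that $\im\theta_0,\dots,\im\theta_3,\im\ka$ are linearly independent over $\mathbb Q$.

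\subsection{Holomorphic solutions}
Put $X=e^{2\pi iu}$ and $\Xi=q/X$. The next lemma holds for every non-real $\ka$. It is proved in Appendix A.

\begin{lemma}\label{series}
Let $\mathcal V$ be a square matrix which is meromorphic in $(X,\Xi)$ for $|X\Xi|<\rho\le1$, vanishes at the origin, and has poles only where $Xq^k=\pm1$ or $\Xi q^k=\pm1$, $k\in\N$. The equation $4\pi i\ka\,\pa_\tau\Psi=(\pa_u^2-\mathcal V)\Psi$ has a unique solution $e_a\mathcal U$ with $\mathcal U(X,\Xi)$ a power series and $\mathcal U(0,0)=1$. The series converges for $|X|,|\Xi|<1$, $|q|<\rho$. As a function of $a$ it has at most simple poles, which lie in
\[
\mathcal P=\{-l+\ka m/l:\ l,m\in\Z,\ l\ne0,\ m\ge\max(0,-l)\}.
\]
On compact sets, $|\mathcal U|\le C\big(1+\operatorname{dist}(a,\mathcal P)^{-C}\big)$. The solution continues analytically across the lines $y=0$ and $y=t/2$, away from the half-periods. On compact sets there, it obeys the same bound multiplied by $e^{C|a|}|q^{a^2/4\ka}|$.
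\end{lemma}

A unit disc about $a$ contains $O(1+|a|)$ points of $\mathcal P$. So if a function with this bound is regular in a disc of fixed radius about $a$, the maximum principle replaces the factor containing the distance by a power of $1+|a|$.

Let $F_a$ be the solution for $\mathcal V=V$. We claim that near $u=0$
\begin{equation}\label{conn}
F_a=m_+(a)Y_++m_-(a)Y_-,\qquad
m_\pm(a)=\frac{2^{-a}\,\Gamma(1+a)}{\Gamma\big(\frac{1\mp\theta_0+\theta_1+a}2\big)\Gamma\big(\frac{1\mp\theta_0-\theta_1+a}2\big)},
\end{equation}
where $Y_\pm$ is even in $a$ and equals $u^{1/2\pm\theta_0}$ times a holomorphic function of $u^2$. For $f_a$ in place of $F_a$ this is Gauss's connection formula, with local solutions $y_\pm^{(a)}$ that are even in $a$.

The coefficient of $q^m$ in $V$, $m\geq1$, is a polynomial of degree at most $m$ in $\cos2\pi u$. By contiguity, $f_a\cos2\pi u$ is a combination of $f_a$ and $f_{a\pm2}$. Hence
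\[
F_a=q^{a^2/4\ka}\sum_{m\ge0}q^m\sum_{|l|\le m}k_{ml}(a)f_{a+2l}.
\]
So $Y_\pm$ is a formal solution of the same form, with $y_\pm^{(a+2l)}$ in place of $f_{a+2l}$ and leading coefficient $1$. For generic $a$ such a solution is unique. It is therefore even in $a$, which proves \eqref{conn}. At $u=\frac12$ the same formula holds with $\theta_0\leftrightarrow\theta_1$ and an additional factor $e^{\pi ia/2}$. At the upper end one replaces $(a,\theta_0,\theta_1)$ by $(\check a,\theta_2,\theta_3)$.

The two terms of \eqref{conn} are obtained from $F_a$ by analytic continuation in $u$. Hence, for $a=l+\ka s$ with $l\in\Z\setminus0$ and $s\in\mathbb Q\setminus\Z$, regularity of $F$ at $a$ implies regularity at $-a$ and at $-a-2\ka$. These reflections move $a$ into the region $ls>0$, which does not meet $\mathcal P$. So the poles of $F_a$ lie in
\begin{equation}\label{poles}
(-1-\N+\ka\N)\ \cup\ (1-\ka+\N-\ka\N).
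\end{equation}

\subsection{Wave packets}
Let $F'_{a'}$ be obtained from $F_a$ by $(u,\tau,\ka,\theta,a)\to(-\bar u,-\bar\tau,\ka',\theta',a')$. It solves the second equation \eqref{heat}. For $n\equiv n_0+n_1\bmod2$ put
\[
\Phi(n,p)=\cN(a)F_aF'_{a'},\qquad \Lambda=b\Z+b^{-1}\Z,\qquad \Sigma=\tfrac12\Lambda\cup\bigcup_{k,\pm}(\pm\alpha_k+\Lambda).
\]
The poles of $\Phi$ in $p$ lie in $\Sigma$ and are simple. Indeed, the eight factors in the numerator of $\cN$ have at most simple poles, in the eight distinct cosets $\pm\alpha_k+\Lambda$. The zeros of $G_\ka(-a)G_\ka(a+\ka)$ are simple and disjoint from \eqref{poles}. The zeros of $G_{\bar\ka}(1+a')G_{\bar\ka}(1-a'+\bar\ka)$ cancel the poles of $F'_{a'}$.

The functional equation of ${\bf G}$ shows that $\cN(a)/{\bf c}(a)$ is even in $a$, where
\[
{\bf c}(a)=\frac{2^{a+a'}\,{\bf\Gamma}(-a)}{{\bf\Gamma}(\nu_+-\frac a2)\,{\bf\Gamma}(\nu_--\frac a2)} .
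\]
Let $m'_\pm$ be $m_\pm$ with primed parameters. Using ${\bf\Gamma}(x){\bf\Gamma}(1-x)=(-1)^{x-x'}$, we get for both signs
\begin{equation}\label{mixed}
\frac{\cN(-a)}{\cN(a)}=\frac{{\bf c}(-a)}{{\bf c}(a)}=-\frac{m_\pm(a)\,m'_\mp(a')}{m_\pm(-a)\,m'_\mp(-a')} .
\end{equation}
The same identity holds for the coefficients at $u=\frac12$: the exchange $\theta_0\leftrightarrow\theta_1$ and the exponential factors each contribute $(-1)^n$. It also holds at the upper end, since $\cN$ is invariant under $(a,\nu)\leftrightarrow(\check a,\check\nu)$.

Let $\cG$ be the space of entire functions which are $O(e^{-\ve|p|^2})$ in every vertical strip, for some $\ve>0$. Call $f\in\cG$ \emph{admissible} if it is even and vanishes at all points of $\Sigma$ outside the axes $\frac b2\Z$ and $\frac1{2b}\Z$. Since $\mu$ vanishes on the axes, $f\mu\Phi$ is then entire.

The lattice $\Lambda$ has the imaginary period $b-b^{-1}$. So there is a product of theta functions $\Theta$ with simple zeros exactly at $\Sigma$ whose modulus is periodic in the imaginary direction. We may take $\Theta^2$ even. For every $m\ge1$ the functions $\Theta^{2m}e^{p^2}\cosh sp$, $s\in\R$, are admissible. They span a dense subspace of $L^2(\mu)$, also after any exponential weight is inserted.

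\begin{proposition}\label{packet}
For admissible $f$ and large $\delta\notin\frac Q4\Z$, the series
\begin{equation}\label{Psif}
\Psi_f=\frac{2|\ka|}{i}\sum_n\int_{\re p=\delta\operatorname{sgn}(n+1/2)}f(p)\,\mu(p)\,\Phi(n,p)\,dp
\end{equation}
converges and does not depend on $\delta$. It is a solution of \eqref{heat} whose amplitude on every vertical line is $\cN\mu f$.
\end{proposition}

\begin{proof}
Let $|\re p|\le\delta$, with $p$ at a fixed distance from $\Sigma$. If $\re(x+x')$ is bounded, Stirling's formula gives $|{\bf\Gamma}(x)|\sim|x|^{\re(x+x')-1}$ as $|x|\to\infty$. So the modulus of \eqref{mixed} tends to $1$, and the same is true for $\cN(a+2\ka)/\cN(a)$. Away from the cone containing its zeros, $(\log G_\ka)'(x)=O(|x|\log|x|)$ for large $x$. Together with \eqref{mu}, this gives
\[
|\cN(a)|\le C_\delta\,2^{|n|}e^{C_\delta|p|\log(2+|p|)} .
\]
On the contours in \eqref{Psif},
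\[
\big|q^{a^2/4\ka}\,\bar q^{\,a'^2/4\ka'}\big|\le C_\delta\,e^{-2\pi|\ka|\delta t|n|+C_\delta|p|}.
\]
The constant in the factor $e^{C|a|}$ of Lemma \ref{series} does not depend on $\delta$. So for large $\delta$ the series converges absolutely and locally uniformly. Each term is independent of its contour.

Near $\omega_r$, formula \eqref{conn} splits $\Phi$ into four components, and the estimates hold for each of them by the maximum principle. By \eqref{mixed}, the components $Y_+Y'_-$ and $Y_-Y'_+$ cancel between $a$ and $-a$. The other two are bounded and single-valued, with parity $(-1)^{n_r}$. By analytic continuation, $\Psi_f$ satisfies \eqref{refl}. Hence it is a solution.

To find its amplitude, pair it with a free wave of amplitude $\varphi\in C_c^\infty(\mathbb A)$, cut off to $\ve t<y<(\frac12-\ve)t$. In each term move the contour to $i\R$. In this region $F_aF'_{a'}=E_a(1+r_a)$. By Lemma \ref{series}, $fr_a$ and its $u$-derivatives are bounded by $e^{-2\pi\ve t}$ times a power of $1+|n|$ and a Gaussian in $p$. The free wave has finitely many Fourier modes in $\re u$, so integration by parts makes the contributions of $r_a$ summable over $n$. They tend to zero as $t\to\infty$. The main terms tend to $\int\cN\mu f\,\bar\varphi\,da$.
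\end{proof}

Theorem \ref{th1} for generic parameters follows from Lemma \ref{prop}, Propositions \ref{compl} and \ref{packet}, and the density of admissible functions.

\section{Difference equations}

Put $M_b(p)=2\cos2\pi bp$ and $s_\alpha(p)=\prod_{k=1}^4\sin\pi b(\alpha_k+p)$. The Askey--Wilson operator is
\begin{gather*}
D_b^\alpha f=A_\alpha(p)\big(f(p+b)-f(p)\big)+A_\alpha(-p)\big(f(p-b)-f(p)\big)+2\cos\pi b\Big(\sum_k\alpha_k-Q\Big)f(p),\\
A_\alpha(p)=\frac{4s_\alpha(p)}{\sin2\pi bp\,\sin\pi b(2p+b)} .
\end{gather*}
We have $s_\alpha(-p-b)=s_\beta(p)$. The coefficient of $f(p)$ is the same for $\alpha$ and $\beta$, because the two expressions have the same residues and vanish at infinity. It follows that
\begin{equation}\label{green}
\mu\,\big(f\,D_b^\alpha g-g\,D_b^\beta f\big)=\cC(p)-\cC(p-b),
\end{equation}
\[
\cC=\cC[g,f]=-\frac{16\sin(2\pi p/b)}{\sin\pi b(2p+b)}\Big(s_\alpha(p)f(p)g(p+b)-s_\beta(p)f(p+b)g(p)\Big).
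\]
In particular, $D^\beta_b$ is the formal transpose of $D^\alpha_b$ with respect to $\mu$. On $i\R$, complex conjugation takes $D_b^\alpha$ to $D_{1/b}^\beta$ and $M_b$ to $M_{1/b}$.

Let $\cG_b\subset\cG$ consist of the functions with at least double zeros on $\Sigma\setminus\frac b2\Z$, and define $\cG_{1/b}$ likewise. In this section we prove the following.

\begin{proposition}\label{inter}
We have $KD_b^\beta f=M_bKf$ for even $f\in\cG_b$, and $KD_{1/b}^\beta f=M_{1/b}Kf$ for even $f\in\cG_{1/b}$. The same holds for $K^{-1}$ with $\tilde\beta$ and $\tilde\cG_{b^{\pm1}}$.
\end{proposition}

\subsection{An auxiliary point}
Put $g_r=\frac12+\theta_r$, $\gamma=\frac12\sum g_r$ and
\[
w(u,\la)=\sum_{r=0}^3g_r\frac{\vartheta_r(u+2\la)\,\vartheta_0'(0)}{\vartheta_r(u)\,\vartheta_0(2\la)} .
\]
The function $U=w(u,\la)w(-u,\la)+\sum g_r^2\wp_r(u)$ is elliptic in $u$ and has no poles, so it does not depend on $u$. For $\Psi=(\Psi_+,\Psi_-)$ let $(\mathsf D\Psi)_\pm=\pm\pa_u\Psi_\pm-w(\pm u,\la)\Psi_\mp$, and consider the system
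\begin{equation}\label{five}
\ka\,\pa_\la\Psi=\mathsf D\Psi,\qquad 4\pi i\ka\,\pa_\tau\Psi=(\mathsf D^2-U)\Psi .
\end{equation}
Explicitly,
\[
((\mathsf D^2-U)\Psi)_\pm=\Big(\pa_u^2-\sum g_r^2\wp_r\Big)\Psi_\pm-w_u(\pm u,\la)\Psi_\mp .
\]
The two equations are compatible because $4\pi i\,\pa_\tau w=\pa_u\pa_\la w$.

At $\la=0$ we have $w=\gamma/\la+\sum g_r(\log\vartheta_r)'+O(\la)$. So for a scalar function $\psi$ the first equation has a unique formal solution
\[
\cW\psi=\la^{-\gamma/\ka}\big((\psi,\psi)+O(\la)\big).
\]
Its coefficients are holomorphic differential operators in $u$ applied to $\psi$. The construction $\cW$ has two properties that we need.

First, it is covariant under $u\to-u$, which exchanges the components, under translations of $u$ by half-periods, and under the change of channel. In the last two cases one replaces $u$ by $u\pm\la/\ka$ in the holomorphic exponential factor multiplying $\psi$. This follows from the transformation rules of the theta functions.

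Second, $w-g_0/u$ is regular at $u=0$. So $\mathsf D$ preserves the spaces of germs $u^{g_0}(\chi(u),\chi(-u))$ and $u^{-g_0}(\chi(u),-\chi(-u))$ with $\chi$ holomorphic. Hence $\cW Y_\pm$ is $u^{\pm g_0}$ times a holomorphic function.

For $|\im\la|<t/2$, Lemma \ref{series} applies to the second equation \eqref{five}. By compatibility and uniqueness, $e_a\mathcal UA(\la)$ also solves the first equation if $A=(A_+,A_-)$ satisfies its limit at $X=\Xi=0$:
\begin{equation}\label{ode}
\ka A_\pm'=\pm\pi iaA_\pm-\pi\,\frac{\sigma_1e^{\mp2\pi i\la}+\sigma_2}{\sin2\pi\la}\,A_\mp,\qquad \sigma_1=g_0+g_1,\quad\sigma_2=g_2+g_3 .
\end{equation}
The exponents at $\la=0$ are $\pm\gamma/\ka$. Let $\Pi$ be the projection onto the solutions with exponent $-\gamma/\ka$, defined by the monodromy around $\la=0$. Eliminating $A_+-A_-$, we find that the solution with this exponent has
\begin{equation}\label{2F1}
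A_++A_-=(-i\sin\pi\la)^{-\frac\gamma\ka}(\cos\pi\la)^{\frac{\sigma_2-\sigma_1}{2\ka}}\,
{}_2F_1\Big(\frac{a-\sigma_1}{2\ka},\frac{-a-\sigma_1}{2\ka};\frac12-\frac\gamma\ka;\sin^2\pi\la\Big).
\end{equation}
At $\la=0$ and on vectors $(\psi,\psi)$, the second equation \eqref{five} is the first equation \eqref{heat}. So \eqref{2F1} gives a constant multiple of $\cW F_a$. In particular, $\cW F_a$ converges.

Put $Y=e^{2\pi i\la}$. Let $Z_a^\pm$ be the solutions of \eqref{five} with
\[
A=e^{\pi ia\la/\ka}\big((1,0)+O(Y)\big)\qquad\text{and}\qquad A=e^{-\pi ia\la/\ka}\big((-\sigma_1/a,1)+O(Y)\big),
\]
respectively. Define
\[
d^+(a)=\frac{2^{a/\ka}\,\Gamma(-\frac a\ka)}{\Gamma\big(-\frac{a+\sigma_1}{2\ka}\big)\Gamma\big(\frac12-\frac{a+\sigma_2}{2\ka}\big)},\qquad
d^-(a)=\frac{2^{-a/\ka-1}\,\Gamma(1+\frac a\ka)}{\Gamma\big(1+\frac{a-\sigma_1}{2\ka}\big)\Gamma\big(\frac12+\frac{a-\sigma_2}{2\ka}\big)},
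\]
and let $d_*^\pm$ be obtained by $\sigma_{1,2}\to-\sigma_{1,2}$. The connection formula for \eqref{2F1} gives
\begin{equation}\label{proj}
\cW F_a\propto W_a:=d^+(a)Z_a^++d^-(a)Z_a^-,\qquad \Pi Z_a^\pm=\frac{2\pi\,d_*^\mp(a)}{\cos(\pi\gamma/\ka)}\,W_a ,
\end{equation}
with a proportionality factor independent of $a$. For the second formula, note that $(\ka,a)\to(-\ka,-a)$ exchanges $d^\pm$ and $d_*^\pm$, and that $A_+A^*_-+A_-A^*_+$ is constant if $A^*$ solves \eqref{ode} for $(-\ka,-a)$. By the reflection formula,
\begin{equation}\label{eta}
2\pi\,d^\pm(a)\,d_*^\mp(a)=\eta(\pm a),\qquad
\eta(a)=\frac{\sin\frac{\pi(\sigma_1+a)}{2\ka}\cos\frac{\pi(\sigma_2+a)}{2\ka}}{\sin\frac{\pi a}\ka},\qquad
\eta(a)+\eta(-a)=\cos\frac{\pi\gamma}\ka .
\end{equation}

\subsection{Continuation to $\la=\tau/2$}
A hat will denote the replacement $(g_1,g_3)\to(-g_1,-g_3)$. We have $w(u,\la+\tau/2)=X^{-1}\hat w(u,\la)$ and $w(-u,-\la)=-w(u,\la)$. Hence the involution
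\begin{equation}\label{inv}
\hat\Psi_\mp(u,\la)=e^{\pm\pi iu}\,e^{\pi i(\tau/4-\la)/\ka}\,\Psi_\pm(u,\tau/2-\la)
\end{equation}
takes $-(\mathsf D+\pi i)$ to $\hat{\mathsf D}$, and solutions of \eqref{five} to solutions of the hatted system. We claim that it identifies
\begin{equation}\label{match}
Z_a^\pm=\hat Z_{a\pm1}^\mp .
\end{equation}

Give $X$ and $Y$ degree $1$, and $q$ degree $2$. By the product formulas for theta functions, $\wp_r$ and $w(-u,\la)$ contain only monomials of positive degree, and $w(u,\la)$ contains only monomials of nonnegative degree. Therefore
\[
Z_a^+=e_a(u+\la/\ka)\big((1,0)+\text{terms of positive degree}\big).
\]
Similarly, $Z_a^-/e_a(u-\la/\ka)$ has a first component of nonnegative degree, and its second component is $1$ plus terms of positive degree. It follows that \eqref{inv} turns $\hat Z_{a+1}^-$ into a solution of the same form as $Z_a^+$.

Consider a monomial $X^lY^kq^m$ of lowest degree in the difference of these two solutions. In the second component the $\la$-equation gives $a+\ka k+l=0$, which is impossible for generic $a$. In the first component it then gives $\ka k=l$, so $k=l=0$. The $\tau$-equation finally gives $m=0$, whereas the degree is positive. So the difference vanishes. This proves \eqref{match} for the upper sign, and the lower sign follows because \eqref{inv} is an involution.

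Formulas \eqref{proj} and \eqref{match} continue $\cW F_a$ along the segment from $0$ to $\tau/2$ and around both endpoints. The gamma quotients above and the solutions of \eqref{ode} that we use are $O(e^{C|a|})$ away from their poles. So this continuation obeys the bound of Lemma \ref{series} away from $\Z+\ka\Z$. It has poles in $a$ only where $F_a$ has them, and they are simple, because this is true for its expansion at $\la=0$.

Let $\hat\Pi$ be the projection onto the exponent $-\hat\gamma/\ka$ at $\la=\tau/2$. Define operators $L$ and $\mathsf L$ by
\[
\cW L\psi=\cos\frac{\pi\gamma}\ka\,\cos\frac{\pi\hat\gamma}\ka\ \Pi\hat\Pi\,\cW\psi,\qquad
\mathsf L=(-1)^{n_0+n_2}\Big(4L-2\cos\frac{\pi(g_1+g_3)}\ka\Big).
\]
By \eqref{proj}, \eqref{eta} and \eqref{match},
\begin{gather*}
LF_a=\ell^+(a)F_{a+2}+\ell^-(a)F_{a-2}+\big[\eta(a)\hat\eta(-a-1)+\eta(-a)\hat\eta(a-1)\big]F_a,\\
\ell^\pm(a)=4\pi^2\,d^\pm(a)\,\hat d_*^\pm(a\pm1)\,\hat d^\pm(a\pm1)\,d_*^\pm(a\pm2).
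\end{gather*}
The shift $a\to a+2$ with $a'$ fixed is $(n,p)\to(n+2,p+b)$. The second equation \eqref{G} gives
\[
\frac{\cN(a,a')}{\cN(a+2,a')}=\frac{d_*^-(a)\,\hat d_*^-(a+1)}{\hat d_*^+(a+1)\,d_*^+(a+2)} .
\]
So for $\Phi$ the coefficients $\ell^\pm(a)$ are replaced by $\eta(\pm a)\hat\eta(1\pm a)$. By \eqref{key},
\[
4\eta(a)\hat\eta(a+1)=(-1)^{n_0+n_2}A_\alpha(p),\qquad
\cos\frac{\pi(g_0+g_2)}\ka=(-1)^{n_0+n_2}\cos\pi b\Big(\sum\alpha_k-Q\Big).
\]
Using the last identity in \eqref{eta} for the diagonal term, we obtain
\begin{equation}\label{Ls}
\mathsf L\Phi=D_b^\alpha\Phi ,
\end{equation}
where a shift of $p$ by $\pm b$ is accompanied by a shift of $n$ by $\pm2$.

In the second channel the segment $[0,\tau/2]$ becomes $[0,\frac12]$, and $\tilde\sigma_2=g_1+g_3$. So there $L$ is diagonal. Gauss's connection coefficients for \eqref{2F1} between $\sin^2\pi\la=0$ and $1$ give its eigenvalue $\cos\frac{\pi(\tilde a+\tilde\sigma_2)}{2\ka}\cos\frac{\pi(\tilde a-\tilde\sigma_2)}{2\ka}$. Since $\tilde n\equiv n_0+n_2\bmod 2$, this means that
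\begin{equation}\label{Lt}
\mathsf L\tilde\Phi=M_b(\tilde p)\,\tilde\Phi .
\end{equation}

The complex conjugate of a solution satisfies \eqref{heat} with $(-\ka,-\ka')$, and we apply to it the same construction with $-\ka$ and the same $w$. On $\LL_0$ the holomorphic factor of $\overline\Phi$ is $F_a$ with $(\ka,a)\to(-\ka,-a)$. This substitution exchanges $d^\pm$ and $d^\pm_*$, so it transposes the matrix of $L$. Also $\overline\cN\propto1/(\mu\cN)$ by \eqref{mu}. Hence, for the meromorphic continuations from $i\R$,
\begin{equation}\label{Lbar}
\mathsf L\overline\Phi=D_b^\beta\,\overline\Phi,\qquad \mathsf L\overline{\tilde\Phi}=M_b(\tilde p)\,\overline{\tilde\Phi}.
\end{equation}

\subsection{Proof of Proposition \ref{inter}}
Fix $\tau=i$. By the estimates in the proof of Proposition \ref{packet}, the operations $\cW$, $\Pi$ and $\hat\Pi$ can be applied term by term to wave packets of either channel and to their conjugates. Near $u=0$ the mixed components cancel as before. The remaining ones behave as $u^{g_0}\bar u^{g_0'}$ and $u^{-g_0}\bar u^{1-g_0'}$, so they are bounded. The same is true at the other half-periods.

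Let $\psi$ be a wave packet and $\psi^*$ a conjugate wave packet. Let $\Psi$ and $\Psi^*$ be any branches in $\la$ of $\cW\psi$ and $\cW\psi^*$. The first equation \eqref{five} gives
\[
\ka\,\pa_\la(\Psi_+\Psi^*_-+\Psi_-\Psi^*_+)=\pa_u(\Psi_+\Psi^*_--\Psi_-\Psi^*_+).
\]
By the covariance of $\cW$, both expressions in brackets are doubly periodic in $u$. They are also bounded. By Stokes' theorem, the integral of the first one over the torus does not depend on $\la$. This pairing is therefore invariant under the monodromy in $\la$, so $\Pi$ and $\hat\Pi$ are symmetric with respect to it. Letting $\la\to0$, we obtain
\begin{equation}\label{sym}
\int(\mathsf L\psi)\,\psi^*\,d^2u=\int\psi\,(\mathsf L\psi^*)\,d^2u .
\end{equation}

Let $f\in\cG_b$ be even. Then $D_b^\beta f$ is admissible. We claim that $\cC[\Phi,f]$ is entire for each $n$. Outside $\frac b2\Z$ its poles are cancelled by the zeros of $f$. On $\frac b2\Z$ they are cancelled by $\sin(2\pi p/b)$, except possibly at $p=-b/2$. At this point $s_\alpha=s_\beta$ and $f(p)=f(p+b)$. Moreover, $\Phi(n+2,p+b)-\Phi(n,p)$ is regular there, since otherwise \eqref{Ls} would give $\mathsf L\Phi$ a double pole. This proves the claim.

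The right-hand side of \eqref{green} now telescopes in \eqref{Psif}, and we get $\mathsf L\Psi_f=\Psi_{D_b^\beta f}$. Take $\psi=\Psi_f$ and $\psi^*=\overline{\tilde\Psi_g}$ in \eqref{sym}. By \eqref{Lbar},
\[
(KD_b^\beta f,g)=(Kf,M_{1/b}\,g)
\]
for all $g$ admissible in the second channel. Such $g$ form a core for $M_{1/b}=M_b^*$, so the first relation follows.

For even $f\in\cG_{1/b}$, the same summation with \eqref{Lbar} gives $\mathsf L\overline{\Psi_f}=\overline{\Psi_{D^\beta_{1/b}f}}$. Taking $\psi=\tilde\Psi_g$, $\psi^*=\overline{\Psi_f}$ and using \eqref{Lt}, we get the second relation. The statement about $K^{-1}$ follows by exchanging the channels. \qed

\section{Computation of the kernel}\label{kernel}

Put $R(p,\tilde p)=J(p,\tilde p)/\big(S_b(\alpha_1\pm p)S_b(\tilde\alpha_1\pm\tilde p)\big)$. Up to a constant this is the function of Ruijsenaars, who proved that
\begin{equation}\label{AW}
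D_b^\alpha R=M_b(\tilde p)R\quad\text{in }p,\qquad D_b^{\tilde\alpha}R=M_b(p)R\quad\text{in }\tilde p ,
\end{equation}
see \cite{Ruij} and also \cite[Section 4]{DSS}. These equations extend from real $b$ to $\re b>0$ by analyticity. Let $\cR$ be the operator on the right-hand side of \eqref{main} with $\zeta=1$. Its kernel is $\tilde w(\tilde p)R(p,\tilde p)$, where $\tilde w=\prod_{k=1}^4S_b(\tilde\alpha_k\pm\tilde p)$.

In Appendix B we check the following facts. The operator $\cR$ is bounded and nonzero. For $\tilde p\in i\R$, the only singularities of $R$ in the strip $|\re p|\le Q/2$ are simple poles at $p=\pm\beta_k$. In this strip $R$ grows at most exponentially.

Difference equations alone would allow $K$ to differ from $\cR$ by elliptic factors. To exclude these, we control the poles of the functions in the image of $K^{-1}$.

\subsection{An invariant domain}
The operators $M_b,D_b^{\tilde\beta}$ commute with $M_{1/b},D_{1/b}^{\tilde\beta}$. A word in the first two is a difference operator which preserves polynomials in $M_b$. By Lagrange interpolation at the points $M_b(p+jb)$, its coefficients have at most simple poles, and these lie in $\frac12\Lambda$. The same holds for $1/b$.

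Take the even functions in $\cG$ with zeros of order at least four on $\tilde\Sigma$. Let $\cG_\infty$ be the span of their images under all words in the four operators. Then $\cG_\infty\subset\tilde\cG_b\cap\tilde\cG_{1/b}$, and $\cG_\infty$ is a core for $M_b$.

Put $\cK=K^{-1}\cG_\infty$ and $\Delta_b=K^{-1}M_bK$. By Proposition \ref{inter}, $\cK$ is stable under $M_{b^{\pm1}}$ and $\Delta_{b^{\pm1}}$. In particular, $e^{C|p|}k\in L^2(\mu)$ for all $k\in\cK$ and all $C$. Since $\Delta_b^*=\Delta_{1/b}$, the same proposition gives
\begin{equation}\label{weak}
\int_{i\R}(\Delta_bk)\,g\,\mu\,dp=\int_{i\R}k\,(D_b^\alpha g)\,\mu\,dp,\qquad k\in\cK,\quad g\in\cG_b .
\end{equation}
Here $g$ need not be even, because its odd part contributes to neither side.

\subsection{Analytic continuation}
For $k\in\cK$ put
\[
k^\sharp=\Delta_bM_b^2k-\big(M_b(p)+M_b(p-b)\big)\Delta_bM_bk+M_b(p)M_b(p-b)\,\Delta_bk .
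\]
If $\Delta_b$ is replaced by $D_b^\beta$, only the shift by $+b$ survives in this expression. Its coefficient is $c_bs_\beta(p)$, where $c_b=64\sin\pi b^2\sin2\pi b^2\ne0$. So \eqref{weak} implies
\[
\int_{i\R}k^\sharp g\,\mu\,dp=c_b\int_{i\R}k(p)\,(\mu s_\beta g)(p-b)\,dp .
\]
Take $g=\Theta^2e^{\ve p^2+sp}$ with $s\in\R$. By the Paley--Wiener theorem, $\Theta^4e^{\ve p^2}k$ belongs to the Hardy space $H^2$ of the strip $0<\re p<Q/2$ for every $\ve>0$, and
\begin{equation}\label{shift}
c_b\,s_\beta(p)\,k(p+b)=k^\sharp(p).
\end{equation}
By evenness, $k$ is meromorphic for $|\re p|<Q/2$. Its poles lie in $\Sigma$. None of them lies on $i\R$, because $k$ is even and belongs to $L^2(\mu)$. The function $k^\sharp$ is a combination of elements of $\cK$ with entire coefficients. So \eqref{shift} continues every $k\in\cK$ meromorphically to $\C$.

Apply \eqref{green} and \eqref{weak} to functions $g$ with zeros of high order on all of $\Sigma$. This gives $\Delta_bk=D_b^\beta k$. Next let $g$ have an arbitrary jet at $-b/2$ and zeros of high order at the other points of $\Sigma$. Such $g$ still belong to $\cG_b$. Now \eqref{weak} says that the residue of $\cC[g,k]$ at $-b/2$ vanishes for all these jets. Hence $k$ is regular at $b/2$.

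The same arguments apply with $1/b$ in place of $b$. So all $k\in\cK$ are regular at
\[
0,\qquad b/2,\qquad b^{-1}/2,\qquad (b-b^{-1})/2 ,
\]
and these points represent the four classes of $\frac12\Lambda/\Lambda$. The function $s_\beta$ does not vanish on $\frac12\Lambda$. By \eqref{shift}, its analogue for $1/b$ and evenness, all $k\in\cK$ are regular on $\frac12\Lambda$. The other points of $\Sigma$ have real part in $\frac Q2\Z$. We conclude that $k$ is holomorphic for $|\re p|<Q/2$, and that $s_\beta(p)k(p+b)$ is regular on $i\R$.

\subsection{Proof of Theorem \ref{th2}}
Fix $\tilde p\in i\R$ and $k\in\cK$, and consider $\cC=\cC[R,k]$ in the closed strip $-Q/2\le\re p\le0$. The factors $s_\alpha$ and $s_\beta$ cancel the poles of $R$ and $k$ on its boundary. The only remaining possible poles are at $p=-b/2\pm1/(2b)$, one on each boundary line. By \eqref{green}, $\cC(p)-\cC(p-b)$ is regular on $i\R$. The two points do not differ by $b$, so both poles are absent.

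Apply Cauchy's theorem to $\cC e^{\ve p^2}$ and let $\ve\to0$. This is justified by the Hardy bound, by \eqref{shift}, and by the decay of $k$ and $k^\sharp$. By \eqref{green} and \eqref{AW} we obtain
\[
\cR\Delta_bk=M_b\cR k .
\]
Thus the bounded operator $\cR K^{-1}$ commutes with the normal operator $M_b$ on a core. The function $M_b$ is injective on $i\R_+$. By Fuglede's theorem, $\cR K^{-1}$ is the multiplication by a function $\tilde e(\tilde p)$.

We repeat the argument in the other channel for $\cR^*$. Up to a sign, its kernel is $\tilde w^{-1}$ times the function $R$ with parameters $\beta$. We have $D_b^{\tilde\alpha}\,\tilde w^{-1}=\tilde w^{-1}D_b^{\tilde\beta}$. So by \eqref{AW} this kernel is an eigenfunction of $D_b^{\tilde\alpha}$ with eigenvalue $M_b(p)$. Its poles in $|\re\tilde p|\le Q/2$ are simple and lie at $\pm\tilde\beta_k$, as required. Hence $\cR^*K$ is the multiplication by a function $\overline{e(p)}$.

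We have shown that $\cR=\tilde eK=Ke$. It follows that $\tilde e\,\cR=\cR\,e$, that is, $(\tilde e(\tilde p)-e(p))R(p,\tilde p)=0$ almost everywhere. Since $R$ is analytic and nonzero, $e$ is a nonzero constant. This proves Theorem \ref{th2} for generic parameters.

It remains to remove the genericity assumption. Approximate the given $\im\theta_r$ by generic values. A weak limit of solutions is a solution, so by Lemma \ref{prop} the parallel transports converge strongly. Hence the limiting transport is also independent of the path. The estimates at the beginning of the proof of Proposition \ref{compl} are uniform in the parameters. So the unitary maps $\varphi\mapsto\Psi(\tau)$ converge strongly, and Theorem \ref{th1} follows. Then $K$ converges strongly as well. The kernel in \eqref{main} is continuous in the parameters and never vanishes identically, so \eqref{main} passes to the limit. \qed

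\appendix

\section{Estimates for the series solutions}

We prove Lemma \ref{series}. Write $\mathcal U=\sum\mathcal U_{lm}X^lq^m$ with $m\ge\max(0,-l)$. The equation is equivalent to the recursion
\[
4\pi^2(l^2+al-\ka m)\,\mathcal U_{lm}=-(\mathcal V\mathcal U)_{lm}.
\]
Since $\ka\notin\R$, for a given $a$ the bracket vanishes for at most one $(l,m)\ne(0,0)$. So the poles are simple.

For every $r$, the number of indices with $|l^2+al-\ka m|\le r$ is bounded uniformly in $a$. Indeed, dividing by $\ka$ and taking the imaginary part gives
\[
|l|\cdot|\,l\im(1/\ka)+\im(a/\ka)|\le r/|\ka| .
\]
This leaves a bounded number of values of $l$, and each of them leaves a bounded number of values of $m$.

Work in the algebra of absolutely convergent series on a closed polydisc, and take $r=\|\mathcal V\|$. Iterate the recursion. The steps through all other indices are summed by a geometric series. Each exceptional index is visited at most once, because $\mathcal V$ raises the total degree in $(X,\Xi)$. Its denominator is at least $\min(|\ka|,\operatorname{dist}(a,\mathcal P))$. This proves convergence and the first bound.

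For the continuation write $e_a\mathcal U=q^{a^2/4\ka}\sum q^mh_m(u)$ and $\mathcal V=\sum q^m\mathcal V_m(u)$. Then
\[
h_m''=\big(\mathcal V_0-\pi^2(a^2+4\ka m)\big)h_m+\sum_{k\ge1}\mathcal V_kh_{m-k}.
\]
Choose $|q|<\rho_1<\rho$. Take a path which starts in $y>0$, avoids the half-periods and satisfies $e^{-2\pi|y|}>\rho_1$, and let $s$ be its arc length. Put $\epsilon_m=1+|a|+\sqrt m$ and
\[
S(s)=\sum_m\rho_1^m\,e^{-C_0\epsilon_ms}\big(|h_m|+|h_m'|/\epsilon_m\big).
\]
Since $\epsilon_m$ increases with $m$, for large $C_0$ we have $S'\le CS$ uniformly in $a$. The value $S(0)$ is bounded by the first part of the proof. The factor $e^{C_0s\sqrt m}$ is absorbed by $(|q|/\rho_1)^m$. This gives the bound near $y=0$. For $y=t/2$, exchange $X$ and $\Xi$.

\section{Properties of the Ponsot--Teschner integral}

The function $S_b$ has simple poles at $-b\N-b^{-1}\N$, satisfies $S_b(x)S_b(Q-x)=1$ and $\overline{S_b(x)}=S_b(\bar x)$, and obeys $|S_b(Q/2-\ve+ix)|\asymp e^{-\pi\ve|x|}$ for large real $x$. So the integrand of \eqref{J} decays exponentially, and $J$ grows at most exponentially in vertical strips.

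In the strip $|\re p|\le Q/2$ the contour is pinched only at $\pm p=\alpha_1,\beta_2,\beta_3,\beta_4$, where $J$ has simple poles for generic parameters. Division by $S_b(\alpha_1\pm p)$ replaces the poles at $\pm\alpha_1$ by poles at $\pm\beta_1$.

For all values of the parameters, $J\not\equiv0$. To see this, place the contour at $\re v=Q/4$ and continue to $\re\tilde p=Q/2$. One residue is picked up, and the remaining integral is regular. On this line the residue has four poles counted with multiplicity, while its factor $S_b(2\tilde p)$ has only one zero. So for generic $p$ the function $J$ has a pole.

To prove that $\cR$ is bounded, we use Kashaev's transform \cite{Kas}
\[
(\mathcal Tf)(v)=\int_{i\R_+}S_b(v\pm p)f(p)\,\mu(p)\,|dp|,\qquad f\in C_c^\infty(i\R_{>0}).
\]
The hyperbolic beta integral (see \cite[Appendix B]{DSS}) gives
\begin{multline*}
\int_\R S_b(\ve+ix\pm p)\,S_b(\ve-ix\pm p')\,\big|S_b(\tfrac Q2-2\ve+ix)\big|^2dx\\
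=S_b(2\ve\pm p\pm p')\,S_b(Q-4\ve)\,S_b(\tfrac Q2-\ve\pm p)\,S_b(\tfrac Q2-\ve\pm p').
\end{multline*}
Since $S_b(\pm2p)=1/\mu(p)$, the right-hand side tends to a constant multiple of $\delta(|p|-|p'|)/\mu(p)$ as $\ve\to0^+$. Therefore
\[
\limsup_{\ve\to0^+}\int_\R|(\mathcal Tf)(\ve+ix)|^2e^{-4\pi\ve|x|}dx\le C\|f\|^2 .
\]
On the contour $v=\ve+ix$, the product of the last four $S_b$-functions in \eqref{J} is $O(e^{-4\pi\ve|x|})$ uniformly for small $\ve$. The Cauchy--Schwarz inequality now shows that $J$ is the kernel of a bounded form on $L^2(\mu)$.

\end{document}
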